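\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ch}{\mathfrak{ch}}
\DeclareMathOperator{\Ball}{Ball}
\DeclareMathOperator{\Rf}{Ref}
\DeclareMathOperator{\red}{red}

\title{Codes for Multiple Bursts and Deletions over Every Alphabet:\\
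A Constant Factor below the Gilbert--Varshamov Redundancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $q$-ary codes of length $n$ that correct $t$ bursts, where a burst replaces a short substring by another short string. The Gilbert--Varshamov argument gives redundancy $2t\log_q n$, and the best known general bound, due to En Gad, is $(2t-1)\log_q n$. We prove that redundancy
\[
(2\sqrt2-1)\,t\log_q n+O(\log\log n)
\]
suffices whenever no three words are pairwise one burst apart. The constant $2\sqrt2-1<1.829$ depends on neither the alphabet nor the burst length. The theorem applies to $t$ insertions and deletions over any fixed alphabet, to $t$ bursts of exactly $b$ deletions, to $t$ bursts that each replace $b_1$ symbols by $b_2\neq b_1$ arbitrary symbols, and to $t$ substitution bursts with odd error sum. With $n^{s+o(1)}$ reads, the same codes reconstruct from $t$ bursts with coefficient $(2\sqrt2-1)(t-s-1)$.

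The proof describes each word as a sparse modification of a reference word. Near one reference, coding reduces to constant-weight coding, where the packing exponent is attained. A random greedy procedure then merges these local codes. Unrestricted substitution bursts are not covered: we show that the same bound for them would improve all known long codes over large fixed alphabets.
\end{abstract}

\section{Introduction}

\subsection{Overview and related work}

In Levenshtein's reconstruction problem~\cite{Lev01}, a receiver obtains several distinct noisy copies of one codeword and must identify it. More copies, called reads, should allow a code with less redundancy; this exchange was first studied for single edits in~\cite{CKNY}. Yu, Sun, Xu, Ge and Schwartz~\cite{YSXGS} worked it out for the channel $\ch(t,b)$, which introduces up to $t$ bursts of substitutions of length at most $b$. They showed that with $\Theta(n^s)$ reads, the optimal redundancy agrees to first order with that of a code correcting $t-s-1$ bursts. For deletions, the corresponding number of reads was determined in~\cite{PGK}.

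These results reduce reconstruction to a classical unsolved question: what is the coefficient of $\log_q n$ in the optimal redundancy of a code correcting $t$ bursts? For $\ch(t,b)$, the authors of~\cite{YSXGS} placed it between $t$ and $2t$. They conjectured that it is independent of $b$, and asked for codes that improve on their refinement of the Gilbert--Varshamov (GV) bound, which saves a term of order $\log\log n$.

The same gap has been present for insertions and deletions since Levenshtein's original paper~\cite{Lev66}. Alon, Bourla, Graham, He and Kravitz~\cite{ABGHK} saved a $\log\log n$ term there. The first change in the leading coefficient is due to En Gad~\cite{EnGad}, who obtained $2t-1$ for $t\geq2$ substring edits of bounded length over any fixed alphabet. His theorem covers deletions, bursts of deletions and bursts of substitutions alike. Efficient codes with coefficient $2t$ appear in~\cite{GSY,XC}. Bounds for several bursts of $b$ deletions are studied in~\cite{WKYD}. A single burst that deletes $b_1$ symbols and inserts $b_2$ in their place can be corrected with the optimal coefficient $1$; see~\cite{LZ,SLZG}.

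More is known for isolated substitutions. Binary BCH codes attain the coefficient $t$. Nonbinary BCH codes save a fraction of about $1/q$ of the GV redundancy, and for alphabets that are large compared with $t$ the best bound is $2t-2$, proved by Yekhanin~\cite{Yek} following~\cite{YD}. These constructions attach an algebraic label to each coordinate. Deletions move the coordinates and bursts couple neighboring ones, so the constructions do not carry over. To our knowledge, no published bound for deletions or for multiple bursts in general positions gains more than one unit in the coefficient.

\subsection{Our contributions}

We consider a general burst channel, specified by a finite list $\cR$ of permitted substring replacements. We call $\cR$ \emph{triangle-free} if no three words are pairwise one burst apart. This holds, for example, whenever every burst changes the length by $\pm\Delta$ for a fixed $\Delta\neq0$, and whenever every burst flips some parity of the word.

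Our main result, Theorem~\ref{thm:main}, states that for every triangle-free $\cR$ and every fixed $t$, there is a code correcting $t$ bursts with
\[
\red(\cC)\leq(2\sqrt2-1)\,t\log_q n+O(\log\log n).
\]
The saving over the GV coefficient is $(3-2\sqrt2)t>0.171t$. It is linear in $t$ and uniform in the alphabet and the burst length. The bound improves on~\cite{EnGad} for every $t\geq6$, by a factor $n^{(3-2\sqrt2)t-1-o(1)}$ in the number of codewords. Corollary~\ref{cor:channels} records three cases:
\begin{itemize}
\item $t$ insertions and deletions over any fixed alphabet;
\item $t$ bursts that each replace $b_1$ symbols by $b_2\neq b_1$ arbitrary symbols, including $t$ bursts of exactly $b$ deletions;
\item over $\Z_q$ with $q$ even, $t$ substitution bursts of length at most $b$ whose error values have odd sum.
\end{itemize}

We then turn to reconstruction. Theorem~\ref{thm:recon} shows that over a triangle-free channel with $t$ bursts, $n^s(\log n)^{O(1)}$ reads suffice for a code with redundancy coefficient $(2\sqrt2-1)(t-s-1)$.

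The results have two limitations. They are existence statements and give no efficient encoder. Also, the full channel $\ch(t,b)$ contains triangles unless $q=2$ and $b=1$, so we do not settle the conjecture of~\cite{YSXGS}, and within that channel we improve the bound only for bursts of odd sum. Proposition~\ref{prop:full} explains the difficulty: a constant below $2$ that is valid for all $b$ would also improve the best known nonbinary codes in the Hamming metric.

\subsection{Techniques}

We do not hash a word directly. Instead, we regard it as a \emph{reference} word modified by $w=n^\beta$ widely spaced bursts. Relative to a fixed reference, a word is then a set of $w$ \emph{tokens}, one for each burst. In a triangle-free channel, two such words at distance at most $2t$ differ in at most $2t$ tokens. Power sums of the tokens, as in the constant-weight codes of Graham and Sloane~\cite{GS}, split the words around one reference into $O(n^t)$ codes. Thus the packing exponent is attained locally.

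To merge these local codes, we scan them in random order and keep a word unless an earlier local code comes too close to it. The loss is governed by the number of local codes near a word. Counting nearby words would lead back to $n^{2t}$, but counting nearby local codes gives less. A burst in a fresh position merely adds a token, and the $w$ tokens are interchangeable, so such a burst multiplies the number of references by only $n/w$. A burst next to an existing token has only about $w$ positions. Balancing these effects gives $\beta=1/\sqrt2$.

The merging step is a random greedy argument in the spirit of the randomized decompositions of~\cite{LS,CKR}. For translates of one independent set in a vertex-transitive graph, it gives the known bound of the independence ratio from below by $|A|/|N[A]|$; see~\cite{Zhang}. Passing between a whole space and its spheres goes back to Elias and Bassalygo~\cite{Bas}, who used it for upper bounds. Like En Gad~\cite{EnGad}, we restrict to repeat-free words~\cite{EGYM} and use untouched windows to align two nearby words.

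\subsection{Paper organization}

Section~\ref{sec:prelim} fixes notation and proves two elementary tools. Section~\ref{sec:typical} describes how bursts act on typical words. Section~\ref{sec:codes} constructs the burst-correcting codes, and Section~\ref{sec:recon} applies them to reconstruction. Section~\ref{sec:con} discusses unrestricted substitution bursts and lists open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

Let $\Sigma$ be an alphabet of size $q\geq2$, let $\Sigma^*$ be the set of all finite words over it, and let $[h]=\{1,\dots,h\}$. An \emph{interval} of a word $x$ is $I=[i,j)$ with $0\leq i\leq j\leq|x|$. It carries the substring $x[I]$ formed by letters $i+1,\dots,j$. An empty interval $[i,i)$ marks the place after the first $i$ letters. The \emph{gap} between $[i,j)$ and $[i',j')$ is $\max\{i'-j,\,i-j',\,0\}$. A word is \emph{$k$-unique} if its substrings of length $k$ at different positions are different.

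The redundancy of $\cC\subseteq\Sigma^n$ is $\red(\cC)=n-\log_q|\cC|$. All parameters other than $n$ are fixed, $n$ is sufficiently large, and implied constants may depend on the fixed parameters. We write $f\lesssim g$ if $f\leq g\cdot(\log n)^{O(1)}$.

\subsection{Tools from graph theory and algebra}

For a vertex $x$ of a graph, $N[x]$ denotes the set consisting of $x$ and its neighbors.

\begin{lemma}\label{lem:greedy}
Let $G$ be a finite graph and let $(C_\alpha)$ be a finite indexed family of independent sets covering $V(G)$. For $x\in V(G)$, let $a(x)$ be the number of indices $\alpha$ with $x\in C_\alpha$, and let $a^+(x)$ be the number with $C_\alpha\cap N[x]\neq\emptyset$. Then $G$ has an independent set of size at least $\sum_x a(x)/a^+(x)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:greedy}]
Order the indices uniformly at random, and let $\alpha(x)$ be the first index whose set meets $N[x]$. Keep $x$ if $x\in C_{\alpha(x)}$. This happens with probability $a(x)/a^+(x)$. Suppose that two adjacent vertices $x,y$ are both kept. Then $C_{\alpha(x)}$ meets $N[y]$ and $C_{\alpha(y)}$ meets $N[x]$, so $\alpha(x)=\alpha(y)$. This contradicts the independence of $C_{\alpha(x)}$. The kept vertices are therefore independent, and their expected number is the stated sum.
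\end{proof}

\begin{lemma}\label{lem:newton}
Let $p>t$ be a prime. If $S,S'\subseteq\F_p$ satisfy $|S|=|S'|\leq t$ and $\sum_{a\in S}a^i=\sum_{a\in S'}a^i$ for all $i\in[t]$, then $S=S'$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:newton}]
Since $p>t$, Newton's identities determine the elementary symmetric functions of $S$ from these power sums. Hence $\prod_{a\in S}(X-a)=\prod_{a\in S'}(X-a)$.
\end{proof}

\subsection{Burst metric and channel}

\begin{definition}
A \emph{rule set} of width $b$ is a nonempty set $\cR$ of pairs $(u,v)$ of distinct words of length at most $b$, such that $(u,v)\in\cR$ implies $(v,u)\in\cR$. The empty word is allowed. A \emph{burst} on a word $x$ is a pair $e=(I,v)$, where $I$ is an interval of $x$ and $(x[I],v)\in\cR$. Its result $x\cdot e$ is obtained by replacing $x[I]$ with $v$.
\end{definition}

The result of a burst always differs from the original word. Joining $x$ to each $x\cdot e$ defines an undirected graph $\Gamma_\cR$ on $\Sigma^*$, in which $x$ has at most $|\cR|(|x|+1)$ neighbors. We write $d(x,y)$ for its graph distance, which may be infinite, and put $\Ball_t(x)=\{z\in\Sigma^*:d(x,z)\leq t\}$. The channel $\ch(t,\cR)$ maps $x$ to an arbitrary element of $\Ball_t(x)$. In particular, bursts may overlap, and a burst may act on symbols written by an earlier one.

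\begin{definition}
A set $\cC\subseteq\Sigma^n$ is a \emph{$(t,\cR)$-burst-correcting code} if $d(x,y)\geq2t+1$ for all distinct $x,y\in\cC$. The rule set $\cR$ is \emph{triangle-free} if $\Gamma_\cR$ contains no triangle.
\end{definition}

\begin{example}\label{ex:rules}
The following rule sets are triangle-free.
\begin{enumerate}[(a)]
\item For $b_1\neq b_2$, take all pairs in which one word has length $b_1$ and the other has length $b_2$. Each burst changes the length by $\pm(b_1-b_2)$, and three such changes cannot sum to zero. The case $(b_1,b_2)=(1,0)$ gives single insertions and deletions.
\item For $\Sigma=\Z_q$ with $q$ even, take all pairs $(u,v)$ with $|u|=|v|\leq b$ and $\sum_i(v_i-u_i)$ odd. Each burst flips the parity of the sum of the symbols, so $\Gamma_\cR$ is bipartite.
\end{enumerate}
\end{example}

\subsection{The reconstruction problem}

A set $\cC\subseteq\Sigma^n$ is a \emph{reconstruction code for $\ch(t,\cR)$ with $N$ reads} if
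\[
|\Ball_t(x)\cap\Ball_t(y)|<N\qquad\text{for all distinct }x,y\in\cC.
\]
Any $N$ distinct outputs of the channel then determine the transmitted codeword. For $N=1$ this is a $(t,\cR)$-burst-correcting code.

\section{Bursts on Typical Words}\label{sec:typical}

Fix a rule set $\cR$ of width $b$ and an integer $t\geq1$. Nothing in this section requires $\cR$ to be triangle-free. We use three lengths, all of order $\log n$:
\begin{equation}\label{eq:scales}
k=2\lceil\log_q n\rceil+2,\qquad M=(10t+1)k,\qquad L=3M.
\end{equation}
Since $n$ is large, $k>b$.

Fix a rule $(u_0,v_0)\in\cR$. Let $\cW$ be the set of $k$-unique words of length $n$ in which $u_0$ occurs at least $q^{-b}n/2$ times. We call these words \emph{typical}. The set $\cW$ does not depend on $t$.

\begin{lemma}\label{lem:typical}
We have $|\cW|\geq q^n/2$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:typical}]
In a uniformly random word, two substrings of length $k$ at given different positions agree with probability $q^{-k}$, whether or not they overlap. So the word fails to be $k$-unique with probability at most $\binom n2q^{-k}\leq1/8$. The number of occurrences of $u_0$ has mean at least $(n-b)q^{-b}$ and variance $O(n)$. By Chebyshev's inequality, it is below $q^{-b}n/2$ with probability $o(1)$.
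\end{proof}

\begin{definition}
A \emph{$\Lambda$-decomposition} of a pair of words $(x,y)$ is a factorization
\[
x=A_0U_1A_1\cdots U_hA_h,\qquad y=A_0V_1A_1\cdots V_hA_h,
\]
with $|A_i|\geq\Lambda$ for $0<i<h$. The pair $(U_i,V_i)$ is the $i$-th \emph{zone}; it occupies an interval in each of $x$ and $y$. For $J\subseteq[h]$, we write $x^J$ for the word obtained from $x$ by replacing $U_i$ with $V_i$ for all $i\in J$.
\end{definition}

We allow $U_i=V_i$. The first lemma groups a sequence of bursts into short zones.

\begin{lemma}\label{lem:zones}
Let $\Lambda>b$, and suppose that $y$ is obtained from $x$ by $D$ successive bursts. Then $(x,y)$ has a $\Lambda$-decomposition for which there are positive integers $D_1,\dots,D_h$ with sum $D$ such that, for each $i$:
\begin{enumerate}[(i)]
\item $V_i$ is obtained from $U_i$ by $D_i$ bursts, and $(U_i,V_i)\in\cR$ if $D_i=1$;
\item $|U_i|,|V_i|\leq4\Lambda D_i$.
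\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:zones}]
We use induction on $D$, taking $h=0$ when $D=0$. Let $y=y'\cdot e$ with $e=(I,v)$, and take a decomposition of $(x,y')$ for the first $D-1$ bursts. Consider the smallest interval of $y'$ that contains $I$ and all zones at gap less than $\Lambda$ from $I$. We replace those zones by one new zone on this interval, and assign to it their bursts together with $e$.

Every other zone has gap at least $\Lambda$ from the new one. The new interval contains at most $2\Lambda+b$ letters outside the merged zones, and $e$ writes at most $b$ letters. So on each side the length of the new zone exceeds the total length of the merged zones by at most $4\Lambda$. If no zone was merged, the new zone is the rule used by $e$.
\end{proof}

The next lemma says that, for a $k$-unique word, differences that are far apart must be paid for separately. It applies to an arbitrary decomposition, not only to one produced by Lemma~\ref{lem:zones}.

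\begin{lemma}\label{lem:local}
Let $x$ be $k$-unique, let $d(x,y)\leq2t$, and take any $M$-decomposition of $(x,y)$, with $h$ zones. Then there are nonnegative integers $D_1,\dots,D_h$ with sum at most $d(x,y)$ such that
\[
d(x,x^J)\leq\sum_{i\in J}D_i\qquad\text{for every }J\subseteq[h].
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
We may assume that $h\geq1$. Apply Lemma~\ref{lem:zones} with $\Lambda=k$ to a shortest sequence of bursts from $x$ to $y$. This gives a second decomposition, with at most $2t$ zones, whose total length in $y$ is at most $8tk$.

Let $0<i<h$, and consider the copy in $y$ of the common factor $A_i$ of the given decomposition. The zones of the second decomposition cut it into at most $2t+1$ remaining pieces, of total length at least $M-8tk=(2t+1)k$. Hence $A_i$ contains a window of length $k$ that lies within a common factor of the second decomposition. Each of the two decompositions exhibits an occurrence of this window in $x$. These occurrences coincide, because $x$ is $k$-unique.

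Cut both $x$ and $y$ after the first letter of this window, for each $0<i<h$. We obtain $x=x_1\cdots x_h$ and $y=y_1\cdots y_h$, where $y_i$ arises from $x_i$ by replacing $U_i$ with $V_i$. Every zone of the second decomposition lies in exactly one of these pieces, the same one in $x$ as in $y$. Let $D_i$ be the number of bursts belonging to such zones in the $i$-th piece. These bursts turn $x_i$ into $y_i$, and $\sum_iD_i=d(x,y)$. Performing them only for $i\in J$ turns $x$ into $x^J$.
\end{proof}

Different bursts can have the same result, as happens with deletions from one run. The last lemma of this section rules this out for distant bursts.

\begin{lemma}\label{lem:distinct}
Let $e,e'$ be bursts on a word $r$. Suppose that the part of $r$ between their intervals contains a $k$-unique substring of length $k+b$. Then $r\cdot e\neq r\cdot e'$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:distinct}]
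Write $r=PuZu'Q$, where the two bursts replace $u$ with $v$ and $u'$ with $v'$. If their results agree, then $vZu'=uZv'$. If $|u|=|v|$, this gives $u=v$, which is impossible. Otherwise $Z$ occurs in one word at two offsets that differ by some $\Delta\in[b]$, so $Z$ has period $\Delta$. Every substring of $Z$ of length $k+b$ then contains two equal windows of length $k$, contrary to the hypothesis.
\end{proof}

We will describe local changes as follows. A \emph{patch} with \emph{anchor} $a$ is a sequence of $O(1)$ successive bursts, each starting within distance $O(L)$ of position $a$. For a given anchor, there are $\lesssim1$ patches. When several patches change disjoint parts of a word, we apply them from right to left, so that all anchors refer to positions in the original word. In particular, the bursts of a zone from Lemma~\ref{lem:zones}, with $D\leq2t$ and $\Lambda=O(L)$, form a patch anchored at the left end of that zone.

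\section{Burst-Correcting Codes}\label{sec:codes}

This section proves our main result.

\begin{theorem}\label{thm:main}
Let $q\geq2$ and $t\geq1$ be fixed, and let $\cR$ be a fixed triangle-free rule set over an alphabet of size $q$. For all sufficiently large $n$, there is a $(t,\cR)$-burst-correcting code $\cC\subseteq\cW$ with
\[
\red(\cC)\leq(2\sqrt2-1)\,t\log_q n+O(\log\log n).
\]
\end{theorem}

Throughout the section, $\cR$ is triangle-free and
\[
w=\big\lceil n^{1/\sqrt2}\big\rceil .
\]
We will use that $w^2\geq n$ and $wL=o(n)$.

\subsection{References and tokens}

A set $E$ of bursts on $x$ is \emph{separated} if their intervals have pairwise gaps at least $L$. Such bursts can be performed simultaneously, and we denote the result by $x\cdot E$. For $x\in\cW$ and $j\geq0$, let
\[
\Rf_j(x)=\{x\cdot E: E\text{ is a separated set of }j\text{ bursts on }x\}.
\]
The elements of $\Rf_w(x)$ are the \emph{references} of $x$. They need not have length $n$ or be typical. For $j\leq2w$, every word of $\Rf_j(x)$ has length at most $2n$.

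Let $r=x\cdot E$ with $E$ separated. Each $e\in E$ has a reverse burst on $r$, and these reverse bursts are again separated. Undoing only $e$ gives a neighbor of $r$, which we call a \emph{token}. The set of tokens is
\[
T(x,E)=\{x\cdot(E\setminus\{e\}):e\in E\}.
\]
Between any two of the reverse bursts lies a substring of $x$ of length at least $L$. Lemma~\ref{lem:distinct} therefore gives $|T(x,E)|=|E|$ for $x\in\cW$.

The following lemma is the only place where triangle-freeness is invoked.

\begin{lemma}\label{lem:rigid}
Let $x,y\in\cW$ with $d(x,y)\leq2t$. Let $E$ and $F$ be separated sets of bursts on $x$ and $y$, respectively, with $x\cdot E=y\cdot F$. Then
\[
|T(x,E)\,\triangle\,T(y,F)|\leq d(x,y),
\]
and $T(x,E)=T(y,F)$ if and only if $x=y$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:rigid}]
Put $r=x\cdot E$, and let $\bar E$ and $\bar F$ be the sets of reverse bursts on $r$. Link a member of $\bar E$ to a member of $\bar F$ if their gap is less than $M$. Two bursts linked to the same burst would have gap less than $2M+b<L$, contrary to separation. So the links form a matching. They partition the disjoint union of $\bar E$ and $\bar F$ into \emph{groups}, each consisting of one burst or of one linked pair.

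Bursts in different groups have gap at least $M$. The smallest intervals containing the groups therefore also have pairwise gaps at least $M$. Writing $Z_i$ for the substring of $r$ on the $i$-th of these intervals, we obtain
\[
r=A_0Z_1A_1\cdots Z_hA_h,\qquad x=A_0U_1A_1\cdots U_hA_h,\qquad y=A_0V_1A_1\cdots V_hA_h,
\]
with $|A_i|\geq M$ for $0<i<h$. Here $U_i$ is the result of applying to $Z_i$ the member of $\bar E$ in the $i$-th group, and $U_i=Z_i$ if there is none. The word $V_i$ is defined in the same way from $\bar F$.

The tokens in $T(x,E)$ are the words obtained from $r$ by a single replacement $Z_i\to U_i$ with $U_i\neq Z_i$, and similarly for $T(y,F)$. Tokens from different groups are distinct by Lemma~\ref{lem:distinct}, since each $A_i$ is a substring of $x$. Hence $|T(x,E)\triangle T(y,F)|=\sum_i\tau_i$, where
\[
\tau_i=\begin{cases}
0,&U_i=V_i,\\
1,&U_i\neq V_i\text{ and one of them equals }Z_i,\\
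2,&U_i,V_i,Z_i\text{ are pairwise distinct.}
\end{cases}
\]

\begin{claim}\label{cl:tau}
For every $i$, we have $d(x,x^{\{i\}})\geq\tau_i$.
\end{claim}

\begin{poc}
If $\tau_i\geq1$, then $x^{\{i\}}\neq x$. Suppose that $\tau_i=2$. The word obtained from $x$ by replacing $U_i$ with $Z_i$ is a common neighbor of $x$ and $x^{\{i\}}$. As $\Gamma_\cR$ has no triangle, $x$ and $x^{\{i\}}$ are not adjacent.
\end{poc}

Let $D_1,\dots,D_h$ be given by Lemma~\ref{lem:local}. Claim~\ref{cl:tau} yields $\tau_i\leq D_i$, and so $\sum_i\tau_i\leq d(x,y)$. In particular, the two token sets agree if $x=y$. Conversely, if they agree, then $U_i=V_i$ for all $i$, and thus $x=y$.
\end{proof}

Taking $x=y$ shows that $T(x,E)$ depends only on $x$ and $r=x\cdot E$. From now on we denote it by $T(x,r)$. If $r\in\Rf_j(x)$, then $T(x,r)$ consists of exactly $j$ neighbors of $r$, all of which lie in $\Rf_{j-1}(x)$.

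The number of references can vary exponentially from one word to another. We only need to control how it changes with $j$.

\begin{lemma}\label{lem:growth}
Let $x\in\cW$. Then $\Rf_w(x)$ is nonempty, and for every fixed integer $i$, of either sign,
\[
|\Rf_{w+i}(x)|\lesssim|\Rf_w(x)|\,(n/w)^i,
\]
uniformly in $x$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:growth}]
Let $1\leq j\leq2w$. Join each $r'\in\Rf_j(x)$ to its $j$ tokens in $\Rf_{j-1}(x)$. This bipartite graph has $j|\Rf_j(x)|$ edges. A word $r\in\Rf_{j-1}(x)$ has degree $O(n)$ in it, since $r$ has $O(n)$ neighbors in $\Gamma_\cR$.

For a lower bound on the degree, write $r=x\cdot E$ with $E$ separated and $|E|=j-1$. Only $O(wL)=o(n)$ occurrences of $u_0$ in $x$ have gap less than $L$ from a member of $E$. Among the others, we can greedily select $\Omega(n/L)$ occurrences with pairwise gaps at least $L$. Adding the burst $u_0\to v_0$ at any one of them to $E$ gives a word of $\Rf_j(x)$ that has $r$ as a token. View these additional bursts as bursts on $r$. Between any two of them lie $L$ consecutive letters of $x$, namely those following the left one. By Lemma~\ref{lem:distinct}, their results are distinct.

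Consequently,
\[
\Omega\Big(\frac{n}{jL}\Big)\,|\Rf_{j-1}(x)|\leq|\Rf_j(x)|\leq O\Big(\frac nj\Big)\,|\Rf_{j-1}(x)|.
\]
Since $\Rf_0(x)=\{x\}$, all these sets are nonempty. Applying the appropriate inequality $|i|$ times, with $j=w+O(1)$, proves the bound.
\end{proof}

\subsection{Codes around one reference}

For a word $r$ of length at most $2n$, let
\[
\cA_r=\{x\in\cW: r\in\Rf_w(x)\}.
\]
Choose a prime $p=O(n)$ larger than both $t$ and $|\cR|(2n+1)$. For each $r$, fix an injection $\phi_r$ from the set of neighbors of $r$ into $\F_p$. The \emph{syndrome} of $x\in\cA_r$ is
\[
\sigma_r(x)=\Big(\sum_{z\in T(x,r)}\phi_r(z)^i\Big)_{i\in[t]}\in\F_p^t.
\]
For $\sigma\in\F_p^t$, define the \emph{local code}
\[
\cC_{r,\sigma}=\{x\in\cA_r:\sigma_r(x)=\sigma\}.
\]

\begin{lemma}\label{lem:inner}
Every $\cC_{r,\sigma}$ is a $(t,\cR)$-burst-correcting code.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:inner}]
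Suppose that $x,y\in\cC_{r,\sigma}$ are distinct and $d(x,y)\leq2t$. The sets $T(x,r)$ and $T(y,r)$ both have size $w$. By Lemma~\ref{lem:rigid}, the disjoint sets $T(x,r)\setminus T(y,r)$ and $T(y,r)\setminus T(x,r)$ have the same size, which is between $1$ and $t$. Their images under $\phi_r$ have the same first $t$ power sums, because $\sigma_r(x)=\sigma_r(y)$. This contradicts Lemma~\ref{lem:newton}.
\end{proof}

\subsection{Counting the local codes near a word}

For $x\in\cW$, let
\[
\cP(x)=\{(r,\sigma):\cC_{r,\sigma}\cap\Ball_{2t}(x)\neq\emptyset\}.
\]
The next lemma is where we gain over the GV bound.

\begin{lemma}\label{lem:count}
Uniformly in $x\in\cW$, we have $|\cP(x)|\lesssim|\Rf_w(x)|\cdot n^{(2\sqrt2-1)t}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Every element of $\cP(x)$ has the form $(r,\sigma_r(y))$, where $y\in\cW$, $d(x,y)\leq2t$ and $r\in\Rf_w(y)$. We classify these pairs $(y,r)$ and count each class in two ways.

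For each pair, fix a separated set $F$ of $w$ bursts on $y$ with $y\cdot F=r$. Also fix a decomposition of $(x,y)$ given by Lemma~\ref{lem:zones} with $\Lambda=3L$ and $D\leq2t$. Say that a member of $F$ is \emph{near} a zone if their gap in $y$ is less than $L$. Different zones have gap at least $3L$, so a burst is near at most one zone. We call the $i$-th zone
\begin{itemize}
\item \emph{crowded} if some member of $F$ is near it;
\item \emph{simple} if it is not crowded and $D_i=1$;
\item \emph{multiple} if it is not crowded and $D_i\geq2$.
\end{itemize}
Let $g$, $j$ and $m$ be the numbers of crowded, simple and multiple zones, respectively. Let $f$ be the number of members of $F$ that are near a zone. Since each zone has length $O(L)$ and $F$ is separated,
\begin{equation}\label{eq:types}
g\leq f=O(1),\qquad j+g+2m\leq2t.
\end{equation}
Thus there are $O(1)$ possible \emph{types} $(j,g,m,f)$. From~\eqref{eq:types} and $n\leq w^2\leq n^2$, we get
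\begin{equation}\label{eq:saving}
(w/n)^f\,n^{g+m}\leq w^gn^m\leq w^{2t-j}.
\end{equation}

Let $F_0$ consist of the $w-f$ members of $F$ that are not near any zone. They lie in the common factors of the decomposition, so we may regard them as bursts on $x$. In $x$ they still have gap at least $L$ from every zone and from each other. Each simple zone is also a single burst on $x$. If $S$ denotes the set of these $j$ bursts, then $F_0\cup S$ is separated. Hence
\[
r_0:=x\cdot F_0\in\Rf_{w-f}(x),\qquad r_1:=x\cdot(F_0\cup S)\in\Rf_{w-f+j}(x).
\]
To each zone we associate a patch in two stages. The first stage consists of the $D_i$ bursts of the zone, and the second consists of the members of $F$ near it. These patches change disjoint parts of the word, and none of those parts is changed by $F_0$.

\begin{claim}\label{cl:refs}
The pairs of a given type involve $\lesssim|\Rf_w(x)|\,n^jw^{2t-2j}$ distinct words $r$.
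\end{claim}

\begin{poc}
The word $r$ is obtained from $r_1$ by applying the patches of the $g+m$ zones that are not simple. Each such patch has $O(n)$ possible anchors. By Lemma~\ref{lem:growth} and~\eqref{eq:saving}, the number of choices is
\[
\lesssim|\Rf_{w-f+j}(x)|\,n^{g+m}\lesssim|\Rf_w(x)|\,(n/w)^{j-f}n^{g+m}\leq|\Rf_w(x)|\,(n/w)^jw^{2t-j}.\qedhere
\]
\end{poc}

\begin{claim}\label{cl:pairs}
The number of pairs $(y,r)$ of a given type is $\lesssim|\Rf_w(x)|\,n^jw^{2t-j}$.
\end{claim}

\begin{poc}
Specify $r_0$ and, for each of the $j+g+m$ zones, the left end of the zone in $r_0$ together with its two-stage patch. This determines $r$. We check that it also determines $y$, for which it suffices to recover the left end of each zone in $x$.

No member of $F_0$ is within gap less than $L$ of a zone. So if at least $k$ letters precede the zone in $r_0$, the last $k$ of them immediately precede the zone in $x$ as well. They locate it, since $x$ is $k$-unique. If fewer than $k$ letters precede the zone in $r_0$, then no member of $F_0$ lies to its left, and its position is the same in $x$. In both cases the position is determined. Applying the first stages of the patches to $x$ now gives $y$.

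By Lemma~\ref{lem:growth} and~\eqref{eq:saving}, the number of specifications is
\[
\lesssim|\Rf_{w-f}(x)|\,n^{j+g+m}\lesssim|\Rf_w(x)|\,(w/n)^fn^{j+g+m}\leq|\Rf_w(x)|\,n^jw^{2t-j}.\qedhere
\]
\end{poc}

Each word $r$ contributes at most $p^t=O(n^t)$ elements to $\cP(x)$, and each pair $(y,r)$ contributes one. By Claims~\ref{cl:refs} and~\ref{cl:pairs}, the contribution of one type is therefore
\begin{equation}\label{eq:min}
\lesssim|\Rf_w(x)|\;n^jw^{2t-j}\,\min\{1,\;n^tw^{-j}\}.
\end{equation}
Put $\beta=1/\sqrt2$ and $\theta=(1-\beta)/\beta=\sqrt2-1$. Then $w=\Theta(n^\beta)$, and $\min\{1,X\}\leq X^\theta$ for all $X>0$. So the factor multiplying $|\Rf_w(x)|$ in~\eqref{eq:min} is $O(n^\gamma)$, where
\[
\gamma=j+\beta(2t-j)+\theta(t-\beta j)=(2\beta+\theta)t=(2\sqrt2-1)t.
\]
Summing over the $O(1)$ types completes the proof.
\end{proof}

\subsection{Merging the local codes}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
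Let $G$ be the graph on $\cW$ in which distinct words are adjacent when their distance is at most $2t$. By Lemma~\ref{lem:inner}, the sets $\cC_{r,\sigma}$ are independent in $G$. We apply Lemma~\ref{lem:greedy} to this family, indexed by the pairs $(r,\sigma)$.

A word $x$ belongs to exactly one local code for each of its references, so $a(x)=|\Rf_w(x)|\geq1$. Moreover $a^+(x)=|\cP(x)|$. By Lemmas~\ref{lem:count} and~\ref{lem:typical}, the graph $G$ has an independent set $\cC$ with
\[
|\cC|\geq\sum_{x\in\cW}\frac{|\Rf_w(x)|}{|\cP(x)|}\geq\frac{q^n}{n^{(2\sqrt2-1)t}\,(\log n)^{O(1)}}.
\]
This is the required code.
\end{proof}

\begin{cor}\label{cor:channels}
Fix $q\geq2$ and $t\geq1$. For each of the following channels, there are $q$-ary error-correcting codes of length $n$ with redundancy at most $(2\sqrt2-1)\,t\log_q n+O(\log\log n)$:
\begin{enumerate}[(i)]
\item at most $t$ insertions and deletions in total;
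\item at most $t$ bursts, each replacing $b_1$ consecutive symbols by $b_2$ arbitrary symbols, for fixed $b_1\neq b_2$;
\item for $\Sigma=\Z_q$ with $q$ even, at most $t$ substitution bursts of fixed length at most $b$, each with error values of odd sum. The bursts may be cyclic, as in~\cite{YSXGS}.
\end{enumerate}
\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:channels}]
Apply Theorem~\ref{thm:main} to the rule sets of Example~\ref{ex:rules}. Only cyclic bursts in (iii) need a further argument.

Pass to a largest subcode in which the first $2tb$ and the last $2tb$ symbols are fixed. This costs $O(1)$ redundancy. Suppose that two of its words differ by a sum of at most $2t$ cyclic bursts of odd sum. Split these bursts into connected classes according to the overlap of their cyclic intervals. A class containing a burst that wraps around lies entirely within the fixed positions. It is disjoint from the other classes, so its bursts sum to zero and can be discarded. The two words then differ by at most $2t$ ordinary bursts of odd sum, and hence they are equal.
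\end{proof}

\begin{rmk}
For $w=n^\beta$ with $1/2\leq\beta<1$, the same proof gives the coefficient $(2\beta+1/\beta-1)t$. This equals $2t$ at both ends of the range and is smallest at $\beta=1/\sqrt2$.
\end{rmk}

\section{Reconstruction Codes}\label{sec:recon}

To pass from error correction to reconstruction, we bound the intersection of two balls around typical words. Bounds of this kind were proved for substitution bursts in~\cite{YSXGS} and for deletions in~\cite{PGK}. The following version loses a polylogarithmic factor but holds for every rule set.

\begin{lemma}\label{lem:intersection}
Let $\cR$ be any fixed rule set, and let $0\leq s\leq t-1$. If $x,y\in\cW$ satisfy $d(x,y)\geq2(t-s)-1$, then
\[
|\Ball_t(x)\cap\Ball_t(y)|\lesssim n^s.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:intersection}]
We may assume that the intersection is nonempty, so that $d(x,y)\leq2t$. Fix a decomposition of $(x,y)$ from Lemma~\ref{lem:zones} with $\Lambda=M$, and call its zones \emph{old}. For each $z$ in the intersection, take a decomposition of $(x,z)$ from the same lemma, with $\Lambda=M$ and $D\leq t$, and call its zones \emph{new}. Discard every new zone whose two words are equal.

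A new zone is \emph{far} if, in $x$, it has gap at least $M$ from every old zone. Otherwise it is \emph{close}. Let $j$ be the number of far zones, and let $z'$ be obtained from $x$ by performing only the close zones.

\begin{claim}\label{cl:far}
We have $j\leq s$.
\end{claim}

\begin{poc}
Each far zone uses at least one burst, so $d(x,z')\leq t-j$. We show that the same bound holds for $y$.

The far zones cut $x$ into $j+1$ pieces. In each piece that contains an old or a close zone, take the smallest interval containing all such zones of that piece. This interval has gap at least $M$ from every far zone. These intervals and the far zones together define an $M$-decomposition of $(y,z)$. Changing $y$ only in the zones that are not far gives $z'$.

Apply Lemma~\ref{lem:local} to this decomposition, using that $y$ is $k$-unique and $d(y,z)\leq t$. Each far zone changes the word, so its integer $D_i$ is at least $1$. The remaining $D_i$ sum to at most $t-j$, which gives $d(y,z')\leq t-j$. Therefore $2(t-s)-1\leq d(x,y)\leq2(t-j)$, and so $j\leq s$.
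\end{poc}

The word $z$ is determined by the patches of its new zones. A far zone has $O(n)$ possible anchors. A close zone has only $O(M)$, since it lies within distance $O(M)$ of one of the fixed old zones. By Claim~\ref{cl:far}, there are $\lesssim n^s$ possibilities for $z$.
\end{proof}

\begin{theorem}\label{thm:recon}
Let $\cR$ be a fixed triangle-free rule set, and fix $0\leq s\leq t-1$. For all sufficiently large $n$, there is a reconstruction code $\cC\subseteq\Sigma^n$ for $\ch(t,\cR)$ with $n^s(\log n)^{O(1)}$ reads and
\[
\red(\cC)\leq(2\sqrt2-1)(t-s-1)\log_q n+O(\log\log n).
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:recon}]
If $s=t-1$, take $\cC=\cW$. Otherwise, take the $(t-s-1,\cR)$-burst-correcting code $\cC\subseteq\cW$ of Theorem~\ref{thm:main}. In both cases the redundancy is as stated, and distinct codewords have distance at least $2(t-s)-1$. Lemma~\ref{lem:intersection} bounds the number of reads.
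\end{proof}

\section{Conclusion}\label{sec:con}

We have shown that in every triangle-free burst channel, the GV redundancy can be reduced by a constant factor that is independent of the alphabet and of the burst length. The same factor carries over to reconstruction with polynomially many reads.

The main case left open is the full channel $\ch(t,b)$ of~\cite{YSXGS}. If triangles are present, one burst can exchange a token for another token. The bound in Lemma~\ref{lem:rigid} then doubles, the local codes need $2t$ power sums, and the count~\eqref{eq:min} returns to $n^{2t}$. The following observation indicates that this is not merely a defect of our proof. Let $c(Q,d)$ be the limit inferior, as the length $\ell$ grows, of the least redundancy of a $Q$-ary code with Hamming distance $d$, divided by $\log_Q\ell$.

\begin{prop}\label{prop:full}
If there are $q$-ary codes for $\ch(t,b)$ with redundancy at most $(\gamma+o(1))\log_q n$, then $c(q^b,2t+1)\leq\gamma$.
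\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:full}]
Let $\ell=\lfloor n/b\rfloor$. Pass to a largest subcode in which the last $n-b\ell$ symbols are fixed, and delete those symbols. This does not increase the redundancy. Read each remaining block of $b$ symbols as one symbol of an alphabet of size $Q=q^b$. A change in one block is a single burst, so the resulting code corrects $t$ substitutions. Its redundancy in $Q$-ary symbols is at most $(\gamma+o(1))b^{-1}\log_q n=(\gamma+o(1))\log_Q\ell$.
\end{proof}

Thus an extension of Theorem~\ref{thm:main} to $\ch(t,b)$ for all $b$ would improve the bound $c(Q,2t+1)\leq2t-2$ of~\cite{Yek} by a constant factor, for large $t$ and arbitrarily large $Q$. Similarly, the binary case of the conjecture in~\cite{YSXGS} would imply that the Hamming coefficient $t$ is attained over every alphabet whose size is a power of two. Neither statement is known.

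Three questions remain. Does $\ch(t,b)$ admit a coefficient $(2-\eta)t$ with some $\eta>0$ that depends on $q$ and $b$? How far can the constant $2\sqrt2-1$ be lowered for triangle-free channels, and can it be brought to $1$ for deletions? Finally, can the random ordering of references be replaced by a rule that allows encoding and decoding in polynomial time?

\end{document}
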